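\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbf E}
\def\cF{\mathcal F}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}
\def\cQ{\mathcal Q}
\def\eps{\varepsilon}
\def\dd{\mathsf d}
\def\hk{\mathsf p}
\renewcommand{\d}{\mathrm d}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ins}[2]{[\![#1\,;#2]\!]}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title{The logarithmic exponent of the planar ``true'' self-avoiding walk with general rate function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{``true'' self-avoiding walk} (TSAW) of Amit, Parisi and Peliti is pushed by the negative gradient of its own local time. In the critical dimension two, its displacement has been expected since 1983 to be of order $t^{1/2}(\log t)^{\zeta}$. The physics literature disagrees on $\zeta$. Horv\'ath, T\'oth and Vet\H o conjectured $\zeta=1/4$ for general rate functions.

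We prove that $\zeta=1/4$ in the stationary regime:
\[
\E|X(t)|^2=t\,(\log t)^{1/2+o(1)}.
\]
This holds for every smooth rate function with uniformly increasing odd part and derivatives of at most exponential growth. Exponential rates are included, and no parameter is assumed small. The stationary environment is in general an anharmonic gradient Gibbs measure, for which Gaussian chaos calculus is not available. We construct nearly optimal test vectors in Fock space, remove the nonlinear part of the drift with a Helffer\,--\,Sj\"ostrand corrector, and carry the test vectors over to the Gibbs measure by means of Appell polynomials.
\end{abstract}

\section{Introduction and background}

\subsection{The model}

Fix a smooth rate function $w:\R\to(0,\infty)$ such that
\begin{gather}
\inf_{u\in\R}\big(w'(u)+w'(-u)\big)>0,\label{convex}\\
|w^{(k)}(u)|\le C_ke^{C_k|u|},\qquad k=0,1,2,\dots\label{growth}
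\end{gather}
The TSAW is the nearest neighbour process $X(t)\in\Z^2$, $X(0)=0$, which jumps from $x$ to $y$ at rate $w(\ell(t,x)-\ell(t,y))$. Here
\[
\ell(t,x)=\ell(0,x)+|\{s\le t:X(s)=x\}|
\]
is its local time, with real initial values. This is the continuous time model of \cite{HTV}, and \eqref{convex} is the repulsion condition used there. The basic example is $w(u)=e^{bu}$, $b>0$. The next site $y$ is then chosen with probability proportional to $e^{-b\ell(t,y)}$, which is the rule of \cite{APP}.

\subsection{Conjectures and earlier work}

Renormalization group arguments \cite{APP,OP,PP} predict displacement of order $t^{2/3}$ in $d=1$, $t^{1/2}(\log t)^\zeta$ in $d=2$, and $t^{1/2}$ in $d\ge3$. They do not agree on $\zeta$. Horv\'ath, T\'oth and Vet\H o \cite{HTV} identified a stationary distribution for the local time profile seen from the walker. They proved diffusive bounds in $d\ge3$, and a central limit theorem for a class of rates for which this distribution is Gaussian. For $d=2$ they conjectured $\zeta=1/4$.

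The closest results in $d=2$ concern the stationary self-repelling Brownian polymer, whose environment is Gaussian. T\'oth and Valk\'o \cite{TV} showed that its mean square displacement lies between $t\log\log t$ and $t\log t$ in the sense of Laplace transforms. Cannizzaro and Giles \cite{CG} proved an invariance principle when the coupling tends to zero with the scale. Their formula for the diffusivity supports $\zeta=1/4$.

Logarithmic exponents are known for several other critical models:
\begin{itemize}
\item asymmetric exclusion \cite{LQSY,Y,M};
\item the anisotropic KPZ equation and equations of Burgers type \cite{CET,CMT,CKM};
\item diffusion in a divergence free drift \cite{CHT,CMOW,ABK}.
\end{itemize}
These proofs use a Gaussian or product measure or, in \cite{ABK}, a frozen drift with independent scales. The TSAW has neither structure unless the odd part of $w$ is linear. We know of no earlier superdiffusive bound for it outside that case.

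\subsection{The method}

Nonlinearity is not a small error here. The drift is a nonlinear function of the gradient of the local time, so it has a divergence free component. In the $H_{-1}$ norm this component can diverge at the same logarithmic rate as the linear part. We remove it by using the growth of the local time at the walker's position. The corrector that does this has range polynomial in a parameter $T$. It leaves an error $T^{-\alpha}$ and costs only $T^{o(1)}$. We can therefore choose $T$ so large that the error is negligible against every power of $\log t$, while the cost remains $(\log t)^{o(1)}$.

Several ingredients are borrowed. The variational method comes from \cite{LQSY,Y}, and the iteration with truncated exponentials from \cite{CET,CHT}. The troublesome region of small outgoing momentum, and the cancellation in it, were found in \cite{TV} and studied further in \cite{CG}. The decomposition of the drift is of the type introduced by Varadhan \cite{V}. Its proof uses the Helffer\,--\,Sj\"ostrand equation as in \cite{NS,AW} and a sensitivity estimate in the spirit of \cite{GO}. For Appell polynomials see \cite{AT}.

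Section 2 states the result and Section 3 sets up the functional analytic framework. Section 4 treats the Fock space problem. Section 5 contains the decomposition of the drift, and Section 6 the passage to the Gibbs measure. The proof is completed in Section 7.

\section{Formal setup and results}

Put
\[
V(u):=\int_0^u\big(w(v)-w(-v)\big)\,\d v .
\]
This function is even and $\inf V''>0$. For odd $N$ let $\T=(\Z/N\Z)^2$. On fields $\phi:\T\to\R$, taken modulo constants, define
\[
\d\pi_N(\phi)\ \propto\ \exp\Big\{-\sum_{\{x,y\}}V(\phi(x)-\phi(y))\Big\}\,\d\phi ,
\]
where each edge is counted once. The laws of the gradients are tight, by \eqref{poinc} below. Let $\pi$ be any limit point. It is a gradient Gibbs measure on $\Z^2$ with zero tilt. The \emph{stationary regime} is the one in which the gradient of $\ell(0,\cdot)$ has law $\pi$. The walk then does not explode, and the gradient of $\ell(t,X(t)+\cdot)$ has law $\pi$ for every $t$; see \cite{HTV} and Section 7.

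\begin{theorem}\label{main}
Assume \eqref{convex} and \eqref{growth}, and consider the planar TSAW in the stationary regime.

(1) There is $C<\infty$ such that, for all large $t$,
\begin{equation}\label{mainbound}
K(t)^{-1}\,t\sqrt{\log t}\ \le\ \E|X(t)|^2\ \le\ K(t)\,t\sqrt{\log t},
\end{equation}
where $K(t)=\exp\{C(\log\log t)^{2/3}\}$.

(2) If $w$ and $w'$ grow at most polynomially, then \eqref{mainbound} holds with $K(t)=(\log\log t)^C$.
\end{theorem}

\begin{remarks}
(1) The bounds hold at every large time, not only for Laplace transforms. They give the same exponent $\zeta=1/4$ throughout the class. We do not assume $\inf w>0$ or $\sup V''<\infty$.

(2) The theorem determines the exponent only. We do not remove the factor $K(t)$, and we do not prove the expected Gaussian scaling limit. As in \cite{HTV,TV,CG}, the walk started from $\ell(0,\cdot)\equiv0$ is not covered.
\end{remarks}

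\section{Spaces and operators}

We work on $\T$, and $N$ is taken large after all other parameters have been fixed. Constants may depend on $w$, but not on $N$. We write $\norm{\cdot}_\gamma$ for the norm of $L^\gamma(\pi_N)$ and $\norm\cdot=\norm\cdot_2$. Repeated direction indices $i,l\in\{1,2\}$ are summed, except in \eqref{prod}, \eqref{I3} and where stated.

\subsection{The Gibbs measure}

For an edge $e=(x,i)$ let $\dd z(e)=z(x+e_i)-z(x)$, and let $\dd^*$ be the adjoint of $\dd$. Put
\[
\eta=\dd\phi,\qquad j_e=V'(\eta_e),\qquad \eta_i=\eta_{(0,i)},\qquad j_i=j_{(0,i)}.
\]
We call $j$ the \emph{current}. On functions of $\phi$ define
\[
\tau_xF(\phi)=F(\phi(x+\cdot)),\quad \tau_i=\tau_{e_i},\quad \nabla_i=\tau_i-1,\quad \Delta=-\nabla_i^*\nabla_i,\quad \partial_y=\frac{\partial}{\partial\phi(y)}.
\]
Integration by parts gives $\partial_y^*=-\partial_y+\dd^*j(y)$, and $\dd^*j(0)=\nabla_i^*j_i$. For each $i$,
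\begin{equation}\label{prod}
(\nabla_i^*F)H=\nabla_i^*(F\,\tau_iH)+F\,\nabla_iH .
\end{equation}
The words \emph{even} and \emph{odd} refer to the symmetry $\phi\mapsto-\phi$ of $\pi_N$.

A random edge field $J$ is a \emph{flux} of $F$ if $\partial_yF=\dd^*J(y)$ for all $y$. In that case
\begin{equation}\label{poinc}
\norm{F-\E F}_\gamma\le C\gamma\Big(\sum_e\norm{J_e}_\gamma^2\Big)^{1/2},\qquad\gamma\ge2 .
\end{equation}
For $\gamma=2$ this is the Brascamp\,--\,Lieb inequality \cite{BL}. The general case follows by applying it to $|F-\E F|^{\gamma/2}$. Uniform log-concavity also gives Gaussian tails for $\eta_e$. Hence $\norm{w^{(k)}(\eta_e)}_\gamma\le e^{C_k\gamma}$.

Define a translation invariant seminorm by taking the infimum over fluxes:
\[
[F]_\gamma:=\inf_J\sum_e\norm{J_e}_\gamma\le\sum_y|y|\,\norm{\partial_yF}_\gamma .
\]
Here $|y|$ is the graph distance to $0$, and the inequality comes from routing $\partial_yF$ along a shortest path. By \eqref{poinc} and Young's inequality, for deterministic $c$,
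\begin{equation}\label{avg}
\Big\|\sum_xc(x)\tau_x(F-\E F)\Big\|_\gamma\le C\gamma\,\norm c_{\ell^2}[F]_\gamma .
\end{equation}
The commutator $[\partial_x,\partial_y^*]$ is the Hessian of the energy. This gives Bochner's identity for random $z$:
\begin{equation}\label{boch}
\Big\|\sum_y\partial_y^*z(y)\Big\|^2=\sum_e\E\big[V''(\eta_e)\,\dd z(e)^2\big]+\sum_{x,y}\E\big[\partial_xz(y)\,\partial_yz(x)\big].
\end{equation}

For $r\ge1$, the operator $\rho_r=(1-r^2\Delta)^{-1}$ averages translates against a probability kernel, also denoted $\rho_r$. Standard simple random walk estimates give
\begin{equation}\label{rho}
\norm{\rho_r}_{\ell^2}+\norm{\dd\rho_r}_{\ell^1}\le \frac Cr,\qquad \norm{\dd\rho_r}_{\ell^2}\le \frac{C\sqrt{\log 2r}}{r^2},\qquad\norm{(1-\rho_r)F}_\gamma\le Cr\norm{\nabla F}_\gamma .
\end{equation}

\subsection{The infinitesimal generator}

The profile $\phi_t=\ell(t,X(t)+\cdot)$ is a Markov process with generator
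\[
GF=\sum_{|x|=1}w(\phi(0)-\phi(x))(\tau_xF-F)+\partial_0F .
\]
Using \eqref{prod} and $w(\eta_i)-w(-\eta_i)=j_i$, we find
\[
G=-\nabla_i^*w(\eta_i)\nabla_i+A,\qquad G^*=-\nabla_i^*w(-\eta_i)\nabla_i-A,
\]
where
\begin{equation}\label{A}
AF:=\partial_0F-j_i\nabla_iF=-\partial_0^*F+\nabla_i^*(j_i\tau_iF).
\end{equation}
Thus $G^*$ is the conjugate of $G$ by $\phi\mapsto-\phi$, and $\pi_N$ is stationary. This is the Yaglom reversibility of \cite[Section 3.1]{HTV}.

Let $\lambda>0$ be small and put
\begin{gather*}
\Lambda=\log(1/\lambda),\qquad D(\lambda)=\jap{j_1,(\lambda-G)^{-1}j_1},\\
\norm F_\pm^2=\jap{F,(\lambda-\Delta)^{\pm1}F},\qquad |F|_w=\lambda^{1/2}\norm F+\sum_i\norm{w(-\eta_i)\nabla_iF}.
\end{gather*}
The kernel $c_\lambda$ of $(\lambda-\Delta)^{-1/2}$ satisfies $\norm{c_\lambda}_{\ell^2}^2\le C\Lambda$.

\begin{lemma}\label{var}
Let $\Phi$ be smooth, with $\Phi,\partial_0\Phi\in L^4$. Then
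\[
|\jap{j_1,\Phi}|\le C D(\lambda)^{1/2}\big(|\Phi|_w+\norm{A\Phi}_-\big).
\]
If $\Phi$ is even, then also $D(\lambda)^{1/2}\le C\big(|\Phi|_w+\norm{j_1-A\Phi}_-\big)$.
\end{lemma}

\begin{proof}
Let $W=(\lambda-G)^{-1}j_1$. We have $\inf_u(w(u)+w(-u))>0$, because this positive continuous function dominates $|V'|$. In the identity $\jap{W,-GW}=\lim_{t\to0}(2t)^{-1}\E(W(\phi_t)-W(\phi_0))^2$, keep only paths with one jump. This gives $\jap{W,-GW}\ge c\norm{\nabla W}^2$, so $\norm W_+^2\le CD(\lambda)$.

By Dynkin's formula for the reversed process, $\Phi$ is in the domain of $G^*$. Therefore
\[
\jap{j_1,\Phi}=\lambda\jap{W,\Phi}+\jap{\nabla_iW,w(-\eta_i)\nabla_i\Phi}+\jap{W,A\Phi}.
\]
The first claim follows. For even $\Phi$ the left-hand side vanishes. Substituting the resulting expression for $\jap{W,A\Phi}$ into $D(\lambda)=\jap{W,j_1-A\Phi}+\jap{W,A\Phi}$ gives the second claim.
\end{proof}

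\subsection{An auxiliary Fock space}

Let $\mathfrak h\subset\ell^2(\text{edges})$ be the space of gradient fields, and let $\cF$ be the symmetric Fock space over $\mathfrak h$. Denote exponential vectors by $\mathrm{Exp}(h)=\oplus_k h^{\otimes k}/\sqrt{k!}$. The annihilation operators are defined by $a_e\mathrm{Exp}(h)=h(e)\mathrm{Exp}(h)$. We write $a_i=a_{(0,i)}$. The operator $\sum_ea_e^*a_e$ multiplies by the degree. Translations act on $\cF$, so $\nabla_i$ and $\norm\cdot_\pm$ are defined there too.

The normalized fields $\dd(e^{-ip\cdot x})$, with $p\neq0$ in the dual lattice, are an orthonormal basis of the complexification of $\mathfrak h$. A vector of degree $m$ is thus a symmetric function of momenta $p_1,\dots,p_m$. Its \emph{total momentum} is $p_1+\dots+p_m$. Fix
\[
n=2\lceil3\log\Lambda\rceil+3.
\]
Let $\cF(\eps)$ consist of the vectors of degree at most $n$, all of whose momenta have length at most $\eps$. Let $b_i^*$ be the part of $a_i^*$ that creates a momentum $|p|\le\eps$, and put
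\[
B=b_i^*\nabla_i,\qquad \beta=b_1^*1 .
\]

\section{Test vectors in Fock space}

\begin{proposition}\label{fock}
Let $\Lambda$ be large and $e^{-\Lambda/4}\le\eps\le\Lambda^{-1}$. There are real vectors $F^+$ and $F^-\neq0$ in $\cF(\eps)$, of degree less than $n$ and total momentum at most $\eps/2$, with the following properties. The vector $F^+$ has only even degrees, $F^-$ has only odd degrees, and
\begin{align}
\norm{F^+}_++\norm{\beta+(B-B^*)F^+}_-&\le C\Lambda^{1/4}\log\Lambda,\label{Fplus}\\
\norm{F^-}_++\norm{(B-B^*)F^-}_-&\le C\Lambda^{-1/4}\log\Lambda\;|\jap{\beta,F^-}|.\label{Fminus}
\end{align}
\end{proposition}

\subsection{Reduction to continuous momenta}

For an amplitude $\psi$ define, on vectors of degree $m$,
\[
B_\psi f(p_1,\dots,p_{m+1})=\frac1{\sqrt{m+1}}\sum_{k=1}^{m+1}\psi(p_k,Q-p_k)\,f\big((p_{k'})_{k'\neq k}\big),\qquad Q=\sum_kp_k .
\]
The amplitude of $B$ is $-\theta(p,q)+O(n\eps|q|)$, where $\theta(p,q)=p\cdot q/|p|$. The kernel of $\beta$ is $\sqrt{-1}\,p_1/|p|+O(\eps)$; in this expression $p_1$ is the first coordinate of $p$. By Schwarz's inequality, the error in $B$ and its adjoint have norm $O(n^{3/2}\eps\sqrt\Lambda)=o(1)$ from $\norm\cdot_+$ to $\norm\cdot_-$. Constant factors in $B$ and $\beta$ do not affect the assertion.

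It is therefore enough to treat the following problem. Momenta range over the disc $|p|\le\eps$, with measure $\d p/\pi$ (in this section $\pi$ is the number). We take
\[
B=B_\theta,\qquad\beta(p)=p_1/|p|,
\]
and $\norm\cdot_\pm^2$ has weight $\jap q^{\pm2}$, where $q$ is the total momentum and $\jap q^2=\lambda+|q|^2$. We will find vectors of total momentum at most $\eps/3$. Approximating them by continuous kernels and taking Riemann sums returns us to the torus. Finally one takes real or imaginary parts.

Put $M=\Lambda^2$ and $\nu=(\log\Lambda)^2$. Let $H(Q)$ be a weight. The form $\jap{B_{\psi'}f,HB_\psi f}$ is the sum of the \emph{direct} term
\[
\int|f|^2\int\psi(p,q)\psi'(p,q)H(p+q)\,\d p/\pi
\]
and an \emph{exchange} term, in which different momenta $p,p'$ are created on the two sides. Write $q=Q-p$ and $q'=Q-p'$. Suppose that
\begin{equation}\label{exhyp}
|H(Q)\psi(p,q)\psi'(p',q')|\le C\,|q||q'|\,|p|^{-2}\,1_{\{|p|\ge M\jap q\}} .
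\end{equation}
Fix the other $m-1$ momenta and let $P$ be their sum, so that $q=p'+P$. The kernel
\[
|p|^{-2}\,1_{\{|p'+P|\le|p|/M,\ \sqrt\lambda\le|p|\le\eps\}}
\]
has Hilbert\,--\,Schmidt norm at most $C\sqrt\Lambda/M$. Consequently, under \eqref{exhyp},
\begin{equation}\label{exch}
|\text{exchange term}|\le Cn\sqrt\Lambda\,M^{-1}\norm f_+^2=o(1)\norm f_+^2 .
\end{equation}

\subsection{One step of the iteration}

Let $s(q)=\log_+(\eps/\jap q)$. For $s\ge0$ define $z\ge0$ by $\nu^2e^{2z}=\nu^2+2s$, and set
\[
L_k(s)=\frac\nu2\sum_{m=0}^k\frac{z^m}{m!},\qquad U_k(s)=\frac{\nu^2+2s}{L_k(s)} .
\]
We have $\d s=(\nu^2+2s)\,\d z$ and $0\le\d L_k/\d z\le L_k$. It follows that
\begin{equation}\label{LU}
L_{k+1}(s)=\frac\nu2+\int_0^s\frac{\d s'}{U_k(s')},\qquad U_k(s)\ge2\nu+\int_0^s\frac{\d s'}{L_k(s')} .
\end{equation}
Both $\log L_k$ and $\log U_k$ are $1$-Lipschitz in $s$. Introduce the weights
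\[
H_k^-(q)=\tfrac\nu2\lambda+|q|^2L_k(s(q))\ge\tfrac\nu2\jap q^2,\qquad H_k^+(q)=|q|^2U_k(s(q)).
\]
Take a Lipschitz function $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $R_k=B_{\psi_k}$ by
\[
\psi_k(p,q)=\frac{\theta(p,q)\chi(p,q)}{|p|^2U_k(s(p))},\qquad\chi(p,q)=\chi_0\Big(\frac{8|p|}\eps\Big)\chi_0\Big(\frac{2M\jap q}{|p|}\Big).
\]
This amplitude is odd in $p$ and vanishes unless $M\jap q\le|p|\le\eps/4$. Put
\[
\cQ_k(f)=\jap{R_kf,H_k^+R_kf}+\norm f_+^2 .
\]

\begin{lemma}\label{step}
Let $f$ have fixed degree at most $n$, and let $h=R_kf$. Then
\begin{align}
\nu\norm f_+^2+2\operatorname{Re}\jap{Bf,h}-\cQ_k(f)&\ge\jap{f,H_{k+1}^-f},\label{low}\\
\nu\norm h_+^2+\jap{Bh,(H_k^-)^{-1}Bh}&\le\cQ_k(f).\label{up}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{exch} applies to $\jap{Bf,h}$ and to $\jap{h,H_k^+h}$. The direct term of the first is $\int|f|^2|q|^2I(q)$, where, with $r=|p|$,
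\[
I(q)=\int\frac{\chi}{U_k}\frac{\d r}r\ \ge\ L_{k+1}(s(q))-\frac\nu2-\frac{C\log M}\nu .
\]
Since $\chi^2\le\chi$, the direct term of the second is at most $1+C/M$ times the same quantity. As $I\le\Lambda$, this proves \eqref{low}.

For \eqref{up}, let $Q$ be the total momentum of $h$ and $p'$ the newly created momentum. On the support of $h$ we have $|Q|\ge M\sqrt\lambda/2$. Split $B=B_1+B_2+B_3$ according to the three regions
\[
|p'|\ge M\jap Q,\qquad |p'|<M\jap Q\ \text{ and }\ |p'+Q|>|Q|/M,\qquad |p'+Q|\le|Q|/M .
\]
All quadratic forms below carry the weight $(H_k^-)^{-1}$.

By \eqref{LU}, the direct term of $B_1h$ is at most
\[
\int|h|^2|Q|^2\big(U_k(s(Q))-2\nu+C\Lambda/M\big).
\]
Its exchange term is covered by \eqref{exch}. So is the cross term between $B_1h$ and $(B_2+B_3)h$, whose direct part vanishes.

By Schwarz's inequality, $B_2h$ contributes at most $Cn\nu^{-1}\log M\,\norm h_+^2\le C\norm h_+^2$.

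The vector $B_3h$ is obtained from $f$ by creating two momenta with amplitude
\[
\Psi(p,p',q)=\theta(p',p+q)\,\psi_k(p,q)\,1_{\{|p+p'+q|\le|p+q|/M\}},\qquad|\Psi|\le C|q|/|p| .
\]
We may symmetrize $\Psi$ in $p,p'$. On the support of the symmetrization, $p'=-p+O(|p|/M)$. Both $\theta(p',p+q)$ and $\theta(p,p'+q)$ equal $-|p|+O(|p|/M)$ there. Also $\psi_k$ is odd in $p$, with $p$-gradient $O(|q|/|p|^3)$. Hence the symmetrized amplitude is $O(|q|/(M|p|))$ wherever both indicators equal $1$.

Where exactly one indicator equals $1$, the outgoing momentum $p+p'+q$ lies in an annulus of relative width $O(1/M)$. Schwarz's inequality now bounds the contribution of $B_3h$ by
\[
Cn^2\Lambda\,(\Lambda M^{-2}+M^{-1})\norm f_+^2=o(1)\norm f_+^2 .
\]
The term $-2\nu$ above absorbs $(\nu+C)\norm h_+^2$, and \eqref{up} follows.
\end{proof}

\subsection{Proof of Proposition \ref{fock}}

Put $\cJ(\xi,F)=\nu\norm F_+^2+\nu^{-1}\norm{\xi+(B-B^*)F}_-^2$. We claim that for every $\xi$ of degree $m\le n-2k$ there is $F$, with degrees $m+1,m+3,\dots,m+2k-1$ and total momentum at most $\eps/3$, such that
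\begin{equation}\label{ind}
\cJ(\xi,F)\le\jap{\xi,(H_k^-)^{-1}\xi}.
\end{equation}
For $k=0$ take $F=0$. To pass from $k$ to $k+1$, let $f$ have degree $m$ and put $h=R_kf$. Let $F'$ satisfy \eqref{ind} for the source $Bh$. Orthogonality of different degrees and \eqref{up} give
\[
\cJ(\xi,h+F')\le\nu^{-1}\norm{\xi-B^*R_kf}_-^2+\cQ_k(f).
\]
By quadratic duality, the minimum of the right-hand side over $f$ is
\[
\max_{f'}\Big\{2\operatorname{Re}\jap{\xi,f'}-\nu\norm{f'}_+^2-\max_f\big(2\operatorname{Re}\jap{Bf',R_kf}-\cQ_k(f)\big)\Big\}.
\]
Take $f=f'$ in the inner maximum and use \eqref{low}. The result is at most $\jap{\xi,(H_{k+1}^-)^{-1}\xi}$, which proves the claim.

Now let $k=\lceil3\log\Lambda\rceil$. We have $s(0)\asymp\Lambda$ and $z\le\log\Lambda$, so the truncated exponential is at least $e^z/2$. Thus $L_{k+1}(s(0))$ and $U_k(s(0))$ are both of order $\sqrt\Lambda$. For $\xi=\beta$, \eqref{LU} bounds the right-hand side of \eqref{ind} by $C\sqrt\Lambda$. This gives \eqref{Fplus}.

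For \eqref{Fminus}, take the vector of degree one
\[
h(p)=\frac{\beta(p)\chi(p,0)}{|p|^2U_k(s(p))} .
\]
Then $B^*h=0$, and $\jap{\beta,h}\ge L_{k+1}(s(0))-\nu\ge c\sqrt\Lambda$. The proof of \eqref{up} applies to $h$, with $q=0$ and the vector $qf$ replaced by $e_1$. It bounds the left-hand side of \eqref{up} by $\jap{h,H_k^+h}+1\le2\jap{\beta,h}$. Let $F'$ satisfy \eqref{ind} for the source $Bh$, and put $F^-=h+F'$. Then $\cJ(0,F^-)\le2\jap{\beta,F^-}$ and $\jap{\beta,F^-}\ge c\sqrt\Lambda$. This gives \eqref{Fminus}. \qed

\section{Linearization of the current}

Let $T$ be a large parameter. A smooth function $F$, depending on $T$ and $N$, is \emph{tame} if $\norm F_\gamma+[F]_\gamma\le T^{C_\gamma}$ for every $\gamma<\infty$. Sums, products and translates of tame functions are tame. We write $K$ for a quantity of the form $\exp\{C\sqrt{\log T}\}$. If $w$ and $w'$ grow polynomially, $K$ stands instead for $(\log T)^C$. The constant $C$ may change from line to line.

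\begin{proposition}\label{BG}
There are $\alpha>0$ and $\gamma_0>2$ such that the following holds for large $T$. There exist $\kappa\in[C^{-1},C]$, even tame functions $u_i$, and odd tame functions $g_{il},m_i$, with
\begin{equation}\label{dec}
j_i=\kappa\eta_i+\partial_0^*u_i+\nabla_l^*g_{il}+m_i .
\end{equation}
For all $i,l$, without summation,
\begin{equation}\label{cost}
[m_i]_{\gamma_0}\le T^{-\alpha},\qquad\norm{w(-\eta_l)\nabla_lu_i}+\norm{g_{il}+j_l\tau_lu_i}\le K .
\end{equation}
\end{proposition}

The exponent $\alpha$ may decrease from line to line in the proof. An event has \emph{overwhelming probability} if its complement has probability $O(T^{-k})$ for every $k$.

\subsection{The Langevin dynamics}

Let $P_t$ be the reversible semigroup generated by $-\sum_y\partial_y^*\partial_y$. We run the corresponding diffusion in equilibrium and denote its gradients by $\eta_e(s)$. Put $\sigma_s(e)=V''(\eta_e(s))\ge c$.

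The derivative of the field at $(t,x)$ with respect to the field at $(s,y)$ is the kernel $\hk(s,y;t,x)$ of the equation $\partial_t\xi=-\dd^*\sigma_t\dd\xi$. This is the doubly stochastic transition kernel of a walk with conductances $\sigma$; see \cite{DD}. For $0\le s\le t\le2T$, and all $k$ and $\gamma$,
\begin{equation}\label{heat}
\hk(s,y;t,x)\le\frac C{1+t-s},\qquad\norm{\hk(s,y;t,x)}_\gamma\le C_{k,\gamma}\Big(1+\frac{|x-y|}{\sqrt T}\Big)^{-k}.
\end{equation}
The first bound follows from Nash's inequality, which uses only $\sigma\ge c$.

For the second, start the walk from a uniform point. The environment it sees is stationary, and its time reversal is the walk in the reversed conductances. Its displacement is therefore half the difference of a forward and a backward martingale. Their brackets have $k$-th moments $O(T^k)$, so the displacement has $k$-th moment $O(T^{k/2})$. Translation invariance and $\hk\le1$ give the claim.

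By Duhamel's formula, a derivative $\partial_{y_1}\cdots\partial_{y_m}P_tj_i$ is a conditional expectation of sums and time integrals of products of kernels and derivatives of $V$. In each product the kernels link the points $0,y_1,\dots,y_m$. H\"older's inequality and \eqref{heat} give, for $t\le2T$,
\begin{equation}\label{decay}
\norm{\partial_{y_1}\cdots\partial_{y_m}P_tj_i}_\gamma\le C_{k,m,\gamma}\,T^{C_m}\Big(1+\frac{\max|y_\cdot|}{\sqrt T}\Big)^{-k}.
\end{equation}

We use one regularity result, which is a special case of the oscillation inequality of Andres, Chiarini and Slowik \cite[Theorem 2.4]{ACS}.
\begin{quote}
Let $\partial_t\xi=-\dd^*\sigma_t\dd\xi$ on $Q(r)=[s-r^2,s]\times B(x,r)$, with $r$ large and $\sigma\ge c$. Suppose that the average of $\sigma^4$ over $Q(r)$ is at most $C$. Then $\operatorname{osc}_{Q(\theta_1r)}\xi\le\theta_2\operatorname{osc}_{Q(r)}\xi$, where $\theta_1,\theta_2\in(0,1)$ depend only on $c$ and $C$.
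\end{quote}
Write $\hk_s^y=\hk(0,y;s,\cdot)$. Fix an edge $e$ and a time $s\in[T^{3/4},2T]$. By \eqref{avg} and Jensen's inequality in time, the hypothesis on $\sigma^4$ holds with overwhelming probability along a geometric sequence of radii in $[T^{1/4},T^{3/8}]$. Apply the oscillation inequality to all solutions with $|\xi_0|\le1$. It gives $\sum_y|\dd\hk^y_s(e)|\le T^{-\alpha}$. Combining this with \eqref{heat},
\begin{equation}\label{holder}
\sum_y|\dd\hk_s^y(e)|^2\le\frac C{1+s}\times
\begin{cases}1&\text{always},\\ T^{-\alpha}&\text{with overwhelming probability, if }s\ge T^{3/4}.\end{cases}
\end{equation}

\subsection{The relaxed current is almost linear}

Let $f$ be the uniform probability on $\{|x|\le\sqrt T\}$. For $t_0\in[0,T]$ put
\[
\bar m_i=\frac1T\int_{t_0}^{t_0+T}\sum_xf(x)\,\tau_xP_tj_i\,\d t .
\]

\begin{lemma}\label{conc}
For a suitable $t_0$, we have $\sum_y|y|\,\norm{\partial_y\bar m_i-\E\partial_y\bar m_i}\le T^{-\alpha}$.
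\end{lemma}

\begin{proof}
By symmetry it suffices to fix $i$. Let $k_s(e)=T^{-1}f(x)$ for $e=(x,i)$ and $s\in[t_0,t_0+T]$, and let $k_s(e)=0$ otherwise. Solve
\[
-\partial_sQ_s=\dd^*(\sigma_sZ_s),\qquad Z_s=k_s-\dd Q_s,\qquad Q_{t_0+T}=0 .
\]
Then $\partial_y\bar m_i$ is the conditional expectation of $Q_0(y)$ given the initial field. The energy estimate $\int\sum_e\sigma(\dd Q)^2\le\int\sum_e\sigma k^2$ gives $\E\int\norm{Z_s}_{\ell^2}^2\,\d s\le CT^{-2}$.

By stationarity, $\E\norm{Z_s}_{\ell^2}^2$ depends only on $s-t_0$. Averaging over $t_0$, we can choose $t_0$ so that
\begin{equation}\label{t0}
\E\int_0^{t_0+T}\norm{Z_s}^2_{\ell^2}\frac{\d s}{1+s}\le CT^{-3}\log T .
\end{equation}

Differentiate once more. If $\xi_s$ is the solution of the linearized equation generated by a variation $\xi_0$ of the initial field, then $Q_0(y)$ varies by
\[
\int\jap{Y_s^y,\dd\xi_s}\,\d s,\qquad Y_s^y(e)=V'''(\eta_e(s))\,Z_s(e)\,\dd\hk_s^y(e).
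\]
Split $Y^y$ at time $T^{3/4}$. For either piece $Y$, supported in $[0,S]$, solve
\[
-\partial_s\Psi_s=\dd^*(Y_s-\sigma_s\dd\Psi_s),\qquad\Psi_S=0 .
\]
The corresponding part of $\partial_zQ_0(y)$ is $\Psi_0(z)=\dd^*J(z)$, where $J=\int_0^S(Y_s-\sigma_s\dd\Psi_s)\,\d s$. The energy estimate gives
\[
\int_0^S\norm{\dd\Psi_s}^2_{\ell^2}\,\d s\le C\int_0^S\norm{Y_s}^2_{\ell^2}\,\d s .
\]

We now bound $\sum_y\E\norm J_{\ell^2}^2$. By \eqref{heat}, the terms in which $y$ or an edge is farther than $T$ from the origin contribute $O(T^{-10})$. There are polynomially many remaining terms, and all their moments are polynomially bounded. At each fixed time, all the relevant values of $V''$ and $V'''$ are $T^{o(1)}$ with overwhelming probability. Hence
\[
\sum_y\E\norm J_{\ell^2}^2\le T^{o(1)}\,S\sum_y\E\int_0^S\norm{Y_s}^2_{\ell^2}\,\d s+O(T^{-10}).
\]
Use \eqref{holder} and \eqref{t0}, with $S=T^{3/4}$ for the first piece and $S\le2T$ for the second. The conditional expectation of the sum of the two fields $J$ is a flux of $\partial_y\bar m_i$. So \eqref{poinc} yields
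\[
\sum_y\operatorname{Var}(\partial_y\bar m_i)\le T^{o(1)}\big(T^{3/4}+T^{1-\alpha}\big)T^{-3}\le T^{-2-\alpha'}
\]
for some $\alpha'>0$. By Schwarz's inequality, the terms with $|y|\le T^{1/2+\alpha'/8}$ contribute at most $CT^{-\alpha'/4}$ to the sum in the lemma. The other terms are negligible by \eqref{decay}.
\end{proof}

\subsection{Proof of Proposition \ref{BG}}

\emph{Step 1: a preliminary decomposition.} Put
\[
\Gamma_i=\frac1T\int_{t_0}^{t_0+T}\!\!\int_0^tP_sj_i\,\d s\,\d t,\qquad u_i=\partial_0\sum_x\tau_x\Gamma_i=\sum_y\tau_{-y}\partial_y\Gamma_i .
\]
Then
\begin{equation}\label{LG}
\sum_y\partial_y^*\partial_y\Gamma_i=j_i-\frac1T\int_{t_0}^{t_0+T}P_tj_i\,\d t .
\end{equation}
The left-hand side differs from $\partial_0^*u_i$ by $\sum_y(1-\tau_{-y})\partial_y^*\partial_y\Gamma_i$. The time average on the right differs from $\bar m_i$ by a similar sum of differences of translates. Telescope along shortest paths and use \eqref{decay}. This shows that both differences have the form $\nabla_l^*(\text{tame})$, and that $u_i$ is tame.

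The coefficients $\E\partial_y\bar m_i$ sum to zero. In the same way, therefore,
\[
\sum_y\E[\partial_y\bar m_i]\,\phi(y)=\kappa_{il}\eta_l+\nabla_l^*(\text{tame}),\qquad\kappa_{il}=\sum_yy_l\,\E\partial_y\bar m_i .
\]
The symmetries of the lattice force $\kappa_{il}=\kappa\delta_{il}$. Let $m_i^0$ be $\bar m_i$ minus this linear function. We have obtained
\begin{equation}\label{dec0}
j_i=\kappa\eta_i+\partial_0^*u_i+\nabla_l^*g^0_{il}+m_i^0 ,
\end{equation}
with tame terms of the required parities. Interpolating between Lemma \ref{conc} and the polynomial $L^4$ bound from \eqref{decay} gives $[m_i^0]_{\gamma_0}\le T^{-\alpha}$ for some $\gamma_0>2$.

To bound $\kappa$, let $h\in\mathfrak h$ be a real unit Fourier mode of lowest frequency, and put $Y=\jap{h,\eta}$. Integration by parts gives $\E[\jap{h,j}Y]=1$. By \eqref{poinc}, $\norm Y$ and $\norm{\jap{h,j}}$ are bounded, so $\norm Y\asymp1$. Sum the translates of \eqref{dec0} against $h$ and pair with $Y$. The result is $1-\kappa\norm Y^2=O(T^{-\alpha}+T^C/N)$. Hence $\kappa\asymp1$.

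\medskip\noindent
\emph{Step 2: the energy of the corrector.} Write $u=u_i$. Sum \eqref{LG} over all translates and use \eqref{avg}. This gives $\norm{\sum_y\partial_y^*\tau_yu}\le CN$. The array $\partial_x\tau_yu$ is symmetric in $x,y$, so \eqref{boch} yields
\begin{equation}\label{energy}
\norm{\nabla u}^2+\sum_y\norm{\partial_yu}^2\le C .
\end{equation}
Put $\gamma=2+(\log T)^{-1/2}$, or $\gamma=2+(\log T)^{-1}$ in the case of polynomial growth. Interpolation with $L^4$ gives $\norm{\nabla u}_\gamma\le K$. Define $\gamma'$ by $1/\gamma+1/\gamma'=1/2$. The $L^{\gamma'}$ norms of $w(\eta_e)$, $j_e$ and $V''(\eta_e)$ are at most $K$. In particular $\norm{w(-\eta_l)\nabla_lu}\le K$.

\medskip\noindent
\emph{Step 3: a bound on $Au$ at each scale.} We show that
\begin{equation}\label{sector}
r\norm{\rho_rAu}\le K,\qquad1\le r\le T^C .
\end{equation}
Write $\rho=\rho_r$, and let $j$ be either component of the current. Then $j=\rho j+\nabla_l^*\psi_l$, where $\psi_l=r^2\nabla_l\rho j$. By \eqref{avg} and \eqref{rho}, $\norm{\rho j}_{\gamma'}\le K/r$ and $\norm{\psi_l}_{\gamma'}\le K$. The operator $\rho^{1/2}\nabla_l^*$ has norm at most $1/r$ on $L^2$. Hence \eqref{prod} gives, for every $v$,
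\begin{equation}\label{para}
\norm{\rho^{1/2}(jv)}\le K\big(r^{-1}\norm v_\gamma+\norm{\nabla v}_\gamma\big).
\end{equation}

Split $u=u'+u''$, with $u'=\rho u$. For $u'$ we use the first formula in \eqref{A}. By \eqref{energy},
\[
\norm{\partial_0u'}\le\sum_x\rho(x)\norm{\partial_{-x}u}\le C/r .
\]
Since $\norm{\nabla\nabla u'}_\gamma\le K/r$, \eqref{para} gives $\norm{\rho(j_l\nabla_lu')}\le K/r$.

For $u''$ we use the second formula in \eqref{A}. We have $\norm{u''}_\gamma\le Kr$ and $\norm{\nabla u''}_\gamma\le K$. Thus \eqref{para} gives $\norm{\rho\nabla_l^*(j_l\tau_lu'')}\le K/r$. Finally, \eqref{boch} with $z(x)=\rho(x)\tau_xu''$ gives
\[
\norm{\rho\,\partial_0^*u''}^2\le K\big(\norm{\dd\rho}_{\ell^2}^2\norm{u''}_\gamma^2+\norm\rho_{\ell^2}^2\norm{\nabla u''}_\gamma^2\big)+\norm\rho^2_{\ell^2}\sum_y\norm{\partial_yu''}^2\le K/r^2 .
\]
This proves \eqref{sector}.

\medskip\noindent
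\emph{Step 4: the choice of $g$.} By \eqref{A} and \eqref{dec0},
\[
v_i:=j_i-\kappa\eta_i-m_i^0+Au_i=\nabla_l^*(g^0_{il}+j_l\tau_lu_i).
\]
Since $v_i$ is the divergence of a tame field, \eqref{rho} gives $[\rho_Rv_i]_{\gamma_0}\le T^C/R$. Choose a dyadic $R$, polynomial in $T$, which makes this at most $T^{-1}$. Set
\[
m_i=m_i^0+\rho_Rv_i,\qquad g_{il}=R^2\nabla_l\rho_Rv_i-j_l\tau_lu_i .
\]
Then \eqref{dec} holds. Moreover,
\[
\norm{R^2\nabla\rho_Rv_i}^2\le\jap{v_i,(R^{-2}-\Delta)^{-1}v_i}\le C\sum_{r\le R\text{ dyadic}}r^2\norm{\rho_rv_i}^2\le K .
\]
The last step uses \eqref{sector} for $Au_i$ and \eqref{avg} for the other terms of $v_i$. This proves \eqref{cost}. \qed

\section{From Fock space to the Gibbs measure}

From now on we choose
\begin{equation}\label{T}
\log T=(\log\Lambda)^{4/3}.
\end{equation}
Then $\Lambda$ and $(Cn)^{Cn}$ are $T^{o(1)}$, and $\lambda T^C\to0$ for every $C$. We write $\delta$ for any quantity bounded by a fixed negative power of $T$. All Fock vectors have degree at most $n$.

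\subsection{Appell polynomials}

For $h\in\mathfrak h$ let
\[
e_h=\frac{\exp\{\sqrt\kappa\jap{h,\eta}\}}{\E\exp\{\sqrt\kappa\jap{h,\eta}\}} .
\]
For a function $v$ of the field, define linear maps $\iota$ and $\cC(v)$, and an expression $\ins vf$, by
\[
\iota\,\mathrm{Exp}(h)=e_h,\qquad\cC(v)\mathrm{Exp}(h)=\E[ve_h]\,\mathrm{Exp}(h),\qquad\ins vf=v\,\iota f-\iota\,\cC(v)f .
\]
The first two definitions are read degree by degree in $h$. Thus $\iota f$ is a polynomial in $\eta$, and $\E\iota f$ is the component of $f$ of degree zero. The map $\iota$ commutes with translations and sends even (odd) degrees to even (odd) functions. Also $\E\ins vf=0$.

On Fock space put $\partial_y=\sqrt\kappa\,\dd^*a(y)$. The following identities are checked on exponential vectors, where $\ins v{\mathrm{Exp}(h)}=(v-\E[ve_h])e_h$:
\begin{gather}
\partial_y\iota f=\iota\partial_yf,\qquad\cC(\dd^*j(y))=\partial_y,\qquad\sqrt\kappa\,\ins{\eta_e}f=\iota a_e^*f,\label{I1}\\
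\ins{\partial_y^*v}f=\partial_y^*(v\,\iota f)+\ins v{\partial_yf},\label{I2}\\
\ins{\nabla_l^*v}f=\nabla_l^*\ins v{\tau_lf}+\ins v{\nabla_lf}.\label{I3}
\end{gather}
If $f\in\cF(\eps)$, then
\begin{equation}\label{smooth}
\norm{\nabla f}^2+\sum_y\norm{\partial_yf}^2\le Cn^2\eps^2\norm f^2 .
\end{equation}

\begin{lemma}\label{crude}
For each fixed $\gamma$ we have $\norm{\iota f}_\gamma\le T^{o(1)}\norm f$. Moreover,
\[
\Big\|\sum_x\ins{\tau_xv}{f_x}\Big\|\le T^{o(1)}[v]_{\gamma_0}\Big(\sum_x\norm{f_x}^2\Big)^{1/2},\qquad\norm{\ins vf}_-\le T^{o(1)}[v]_{\gamma_0}\norm f .
\]
\end{lemma}

\begin{proof}
If $f$ has degree $k\ge1$, then $\iota f$ is centered and has flux $\sqrt\kappa\,\iota a_ef$. Since $\sum_e\norm{a_ef}^2=k\norm f^2$, iterating \eqref{poinc} gives $\norm{\iota f}_\gamma\le(C\gamma)^k\sqrt{k!}\,\norm f$.

Let $J$ be a flux of $v$. The centered variable $\sum_x\ins{\tau_xv}{f_x}$ has the flux
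\[
\sum_x(\tau_xJ_{e-x})\,\iota f_x+\sqrt\kappa\sum_x\ins{\tau_xv}{a_ef_x}.
\]
H\"older's and Young's inequalities and the first assertion bound the first sum in $\ell^2(L^2)$. The second sum has lower degree. Induction, with a factor $C\sqrt n$ at each step, proves the second assertion. For the third, take $f_x=c_\lambda(x)\tau_xf$.
\end{proof}

\subsection{Long waves are almost Gaussian}

The loss $T^{o(1)}$ in Lemma \ref{crude} is affordable only in error terms. The next two lemmas handle the main terms.

\begin{lemma}\label{gauss}
Let $\eps_0=T^{-C_0}$, with $C_0$ a sufficiently large constant. For real $f,f'\in\cF(\eps_0)$,
\begin{align}
\norm{(\cC(j_i)-\sqrt\kappa\,a_i)f}&\le\delta\norm f_+,\label{ann}\\
|\E[\iota f\,\iota f']-\jap{f,f'}|&\le\delta\norm f\norm{f'}.\label{iso}
\end{align}
In particular, $\norm{\iota f}_\pm\le2\norm f_\pm$.
\end{lemma}

\begin{proof}
Let $Y=\iota f$. By \eqref{dec}, for $e=(x,i)$,
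\[
\xi(e):=\E[(j_e-\kappa\eta_e)Y]=\E[\tau_xu_i\,\partial_xY]+\E[\tau_xg_{il}\,\nabla_lY]+\E[\tau_xm_i\,Y].
\]
Apply \eqref{smooth}, Lemma \ref{crude} and the dual of \eqref{avg}. They give
\[
\norm\xi_{\ell^2}\le(T^C\eps_0+T^{o(1)-\alpha})\norm f\le\delta\norm f .
\]
The field $e\mapsto\E[j_eY]-\sqrt\kappa\,\E\iota a_ef$ is divergence free, by \eqref{I1}. It differs from $\xi$ by a gradient. By orthogonality, its $\ell^2$ norm is also at most $\delta\norm f$.

On vectors of degree $m$, the operator $\cC(v)$ is a sum over $k\le m$. Its $k$-th term contracts $k$ tensor factors with the functional $f\mapsto\E[v\,\iota f]$ and multiplies by $\binom mk^{1/2}$. The operator $a_e$ has the same description, with the functional $f\mapsto\E\iota a_ef$. Tensoring with the identity preserves the $\ell^2$ bound just proved. Hence, for each $i$,
\[
\sum_x\norm{(\cC(j_i)-\sqrt\kappa\,a_i)\tau_xf}^2\le\delta\norm f^2 .
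\]
Now write $f=\sum_xc_\lambda(x)\tau_x(\lambda-\Delta)^{1/2}f$ and apply Schwarz's inequality. This proves \eqref{ann}.

For \eqref{iso} we use induction on the degree $k$ of $f$. The case $k=0$ is exact. For $k\ge1$ put $f_e=a_ef$. By \eqref{I1},
\[
\iota f=\frac{\sqrt\kappa}k\sum_e\ins{\eta_e}{f_e}.
\]
As a function of $e$, $f_e$ is a gradient, say $f_e=\dd z(e)$. By \eqref{I2} with $v=1$, we get $\sum_e\ins{j_e}{f_e}=\sum_y\partial_y^*\iota z(y)$. Therefore
\[
\E[\iota f\,\iota f']=\frac1k\sum_e\E[\iota a_ef\;\iota a_ef']-\frac1{k\sqrt\kappa}\,\E\Big[\iota f'\sum_e\ins{j_e-\kappa\eta_e}{f_e}\Big].
\]
By \eqref{dec}, \eqref{I2} and summation by parts, the last sum equals
\[
\sum_x\Big(\partial_x^*(\tau_xu_i\,\iota f_{x,i})+\ins{\tau_xu_i}{\partial_xf_{x,i}}+\ins{\tau_xg_{il}}{f_{x+e_l,i}-f_{x,i}}+\ins{\tau_xm_i}{f_{x,i}}\Big).
\]
In the first term, move $\partial_x^*$ onto $\iota f'$. Each of the first three terms then contains a derivative in one tensor factor, which supplies a factor $\eps_0$. The fourth is small by \eqref{cost}. By Lemma \ref{crude}, the pairing with $\iota f'$ is at most $\delta\norm f\norm{f'}$. Each induction step multiplies the earlier error by at most $\sqrt n$, so \eqref{iso} follows.

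The last assertion holds because $\iota$ commutes with $\Delta$.
\end{proof}

\begin{lemma}\label{indep}
Let $v$ be tame, and let $\eps=T^{-C_1}$, where $C_1>C_0$ is sufficiently large depending on the tameness exponents of $v$. For $f\in\cF(\eps)$,
\[
\norm{v\,\iota f}\le(2\norm v+\delta)\norm f .
\]
If $\E v=0$, then also $\norm{\cC(v)f}\le\delta\norm f$.
\end{lemma}

\begin{proof}
By \eqref{avg} and \eqref{rho}, for any $Y$,
\[
|\operatorname{Cov}(v,Y)|\le\norm{\rho_r(v-\E v)}\norm Y+\norm v\norm{(1-\rho_r)Y}\le T^C\big(r^{-1}\norm Y+r\norm{\nabla Y}\big).
\]
Take $r=\eps^{-1/2}$. With $Y=\iota f$, Lemma \ref{crude} and \eqref{smooth} show that the functional $f\mapsto\operatorname{Cov}(v,\iota f)$ has norm at most $\delta$. The description of $\cC(v)$ in the preceding proof then gives the second assertion.

For the first, apply the same inequality to $v^2$ and $Y=(\iota f)^2$. Here $\norm Y\le T^{o(1)}\norm f^2$ and $\norm{\nabla Y}\le T^{o(1)}\eps\norm f^2$. Conclude by \eqref{iso}.
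\end{proof}

\subsection{The corrected test functions}

Let $\vartheta$ be a smooth radial Fourier cutoff at scale $\eps_0$, equal to $1$ for $|p|\le\eps_0/2$ and to $0$ for $|p|\ge\eps_0$. The linear function $\psi=\phi(0)-(\vartheta\phi)(0)$ is odd and tame. By \eqref{poinc}, $\norm\psi^2\le C\log T$. For each $i$ we have $\eta_i-\vartheta\eta_i=-\nabla_i^*\tau_i\psi$. Absorb this term into $g$, keeping the same notation. Then \eqref{cost} still holds, and
\begin{equation}\label{dec2}
j_i=\kappa\,\vartheta\eta_i+\partial_0^*u_i+\nabla_l^*g_{il}+m_i .
\end{equation}
Now fix $\eps=T^{-C_1}$, with $C_1$ large enough for the finitely many tame functions that occur below. This $\eps$ is admissible in Proposition \ref{fock}.

\begin{proposition}\label{transfer}
Let $F\in\cF(\eps)$ be real, of degree less than $n$ and total momentum at most $\eps/2$. Put
\[
\Phi_F=\iota F-u_i\,\iota\nabla_iF .
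\]
Then
\begin{align}
|\Phi_F|_w+\norm{A\Phi_F+\sqrt\kappa\,\iota(B-B^*)F}_-&\le K\norm F_+,\label{t1}\\
|\jap{j_1,\Phi_F}-\sqrt\kappa\jap{\beta,F}|&\le\delta\norm F_+,\label{t2}\\
|u_1|_w+\norm{j_1+Au_1-\sqrt\kappa\,\iota\beta}_-&\le K.\label{t3}
\end{align}
\end{proposition}

\begin{proof}
Write $f_i=\nabla_iF$. We have
\[
\nabla_l\Phi_F=\iota f_l-(\nabla_lu_i)\,\iota f_i-(\tau_lu_i)\,\iota\nabla_lf_i .
\]
Lemma \ref{indep}, \eqref{cost} and \eqref{smooth} therefore give $|\Phi_F|_w\le K\norm F_+$.

By \eqref{I1} and translation covariance, $\partial_0F-\cC(j_i)f_i=\nabla_i^*\cC(j_i)\tau_iF$. The two formulas in \eqref{A} now give
\begin{align*}
A\iota F&=\nabla_i^*\iota\,\cC(j_i)\tau_iF-\ins{j_i}{f_i},\\
-A(u_i\iota f_i)&=\partial_0^*(u_i\iota f_i)-\nabla_l^*\big(j_l(\tau_lu_i)\,\iota\tau_lf_i\big).
\end{align*}
Insert \eqref{dec2} and use \eqref{I2} and \eqref{I3}. The terms $\partial_0^*(u_i\iota f_i)$ cancel, and we obtain the exact identity
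\begin{equation}\label{key}
\begin{aligned}
A\Phi_F={}&\nabla_i^*\iota\,\cC(j_i)\tau_iF-\kappa\ins{\vartheta\eta_i}{f_i}\\
&-\nabla_l^*\Big((g_{il}+j_l\tau_lu_i)\,\iota\tau_lf_i-\iota\,\cC(g_{il})\tau_lf_i\Big)\\
&-\ins{m_i}{f_i}-\ins{u_i}{\partial_0f_i}-\ins{g_{il}}{\nabla_lf_i}.
\end{aligned}
\end{equation}
We estimate its lines in $\norm\cdot_-$, using $\norm{\nabla_l^*Z}_-\le\norm Z$.

The third line is at most $\delta\norm F_+$, by Lemma \ref{crude}, \eqref{cost} and \eqref{smooth}. The second line is at most $K\norm F_+$, by Lemma \ref{indep} and \eqref{cost}. Here $\E g_{il}=0$ because $g_{il}$ is odd.

On $\cF(\eps)$ we have $B^*=\nabla_i^*a_i$, and $\norm{a_i\nabla_iF}\le\delta\norm F_+$. By \eqref{ann}, the first term of the first line thus equals $\sqrt\kappa\,\iota B^*F$, up to an error $\delta\norm F_+$.

By \eqref{I1}, the remaining term is $-\sqrt\kappa\,\iota(B+B')F$, where $B'$ creates only momenta $\eps<|p|\le\eps_0$. The total momentum of $B'F$ is at least $|p|/2$. Schwarz's inequality gives
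\[
\norm{B'F}_-^2\le Cn\log(1/\eps)\norm F_+^2\le K\norm F_+^2 .
\]
Together with Lemma \ref{gauss}, this proves \eqref{t1}.

Next, $\jap{j_1,\iota F}$ is the component of degree zero of $\cC(j_1)F$. By \eqref{ann}, it equals $\sqrt\kappa\jap{\beta,F}$ up to $\delta\norm F_+$. The function $j_1u_i$ is odd and tame, so Lemma \ref{indep} gives $|\E[j_1u_i\,\iota f_i]|\le\delta\norm F_+$. This proves \eqref{t2}.

Finally,
\[
j_1+Au_1=\kappa\,\vartheta\eta_1+\nabla_l^*(g_{1l}+j_l\tau_lu_1)+m_1 .
\]
The last two terms have $\norm\cdot_-$ at most $K$, by \eqref{cost} and \eqref{avg}. The difference $\kappa\,\vartheta\eta_1-\sqrt\kappa\,\iota\beta$ contains only momenta $\eps<|p|\le\eps_0$, and is bounded in the same way as $B'F$. The bound on $|u_1|_w$ follows from \eqref{cost} and $\lambda T^C\to0$.
\end{proof}

\section{Superdiffusive bounds}

We now prove Theorem \ref{main}. By \eqref{T}, $K$ has the form $\exp\{C(\log\Lambda)^{2/3}\}$ in general, and $(\log\Lambda)^C$ in the case of polynomial growth.

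\subsection{The resolvent}

The function $\Phi=\Phi_{F^+}-u_1$ is even. By \eqref{t1}, \eqref{t3} and \eqref{Fplus},
\[
|\Phi|_w+\norm{j_1-A\Phi}_-\le C\norm{\beta+(B-B^*)F^+}_-+K(1+\norm{F^+}_+)\le K\Lambda^{1/4}.
\]
For $\Phi=\Phi_{F^-}$, the bounds \eqref{t1}, \eqref{t2} and \eqref{Fminus} give
\[
|\Phi|_w+\norm{A\Phi}_-\le K\Lambda^{-1/4}|\jap{j_1,\Phi}|,\qquad\jap{j_1,\Phi}\neq0 .
\]
Lemma \ref{var} yields, for small $\lambda$ and all sufficiently large $N$,
\begin{equation}\label{Dbound}
K^{-1}\sqrt\Lambda\le D(\lambda)\le K\sqrt\Lambda .
\end{equation}

\subsection{Bounds at fixed times}

For $f\in L^2$ let $W=(t^{-1}-G)^{-1}f$. Dynkin's formula writes $\int_0^sf(\phi_{s'})\,\d s'$ as a martingale plus
\[
W(\phi_0)-W(\phi_s)+t^{-1}\int_0^sW(\phi_{s'})\,\d s' .
\]
Since $\jap{f,W}=t^{-1}\norm W^2+\jap{W,-GW}$, it follows that
\begin{equation}\label{kv}
\max_{s\le t}\E\Big(\int_0^sf(\phi_{s'})\,\d s'\Big)^2\le Ct\,\jap{f,(t^{-1}-G)^{-1}f}.
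\end{equation}

Lift $X$ to $\Z^2$. The drift of its first coordinate is $-j_1-\nabla_1^*w(\eta_1)$. For $f=\nabla_1^*w(\eta_1)$, the energy bound in the proof of Lemma \ref{var} shows that the right-hand side of \eqref{kv} is $O(t)$. The martingale part of $X_1$ also has variance $O(t)$. Hence
\[
\norm{X_1(t)}=v(t)+O(\sqrt t),\qquad v(t):=\Big\|\int_0^tj_1(\phi_s)\,\d s\Big\| .
\]
The upper bound in \eqref{mainbound} now follows on the torus from \eqref{kv} and \eqref{Dbound}.

For the lower bound, stationarity and \eqref{kv} give, for every $s\ge0$,
\[
v(s)\le\frac st\,v(t)+C\sqrt{tD(1/t)} .
\]
Also $\int_0^\infty e^{-\lambda s}v(s)^2\,\d s=2\lambda^{-2}D(\lambda)$. With $\lambda=1/(Mt)$ we obtain
\[
D\Big(\frac1{Mt}\Big)\le2M\,\frac{v(t)^2}t+\frac CM\,D\Big(\frac1t\Big).
\]
Take $M$ to be a large fixed power of $K$. By \eqref{Dbound}, the last term is at most half of the left-hand side. Thus $v(t)^2\ge K^{-1}t\sqrt{\log t}$. The second coordinate is treated by symmetry. This proves \eqref{mainbound} on the torus, for every large $t$ and all $N\ge N(t)$.

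\subsection{Infinite volume}

By stationarity and \eqref{growth}, the number of jumps up to time $t$ has all moments bounded uniformly in $N$. The law of the walk stopped at time $t$ or at its $k$-th jump depends continuously, in total variation, on finitely many initial gradients. Let $N\to\infty$ along the sequence defining $\pi$, and then let $k\to\infty$. It follows that the walk on $\Z^2$ does not explode, that its environment is stationary, and that $\E|X(t)|^2$ is the limit of the corresponding moments on the tori. Theorem \ref{main} is proved. \qed

\end{document}
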